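\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Optimal H\"older continuity]{Optimal H\"older continuity of the Lyapunov exponent for quasi-periodic Jacobi operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a$ and $b\not\equiv0$ be real analytic on $\TT$, let $\omega$ be irrational, and let
\[
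(H_x\phi)(n)=-b(x+(n+1)\omega)\phi(n+1)-b(x+n\omega)\phi(n-1)+a(x+n\omega)\phi(n).
\]
Suppose that at an energy $E_0$ the acceleration is $\kappa\ge1$ and the Lyapunov exponent satisfies $L(E_0)>2\kappa\beta(\omega)$. We show that $L$ and the integrated density of states are H\"older continuous near $E_0$ with exponent $1/(2\kappa)$. For Diophantine $\omega$ this is the endpoint estimate conjectured by You. For $\beta(\omega)>0$ it also improves the condition $L>4\kappa\beta$ of Han and Schlag. The constant $2\kappa$ cannot be lowered. In particular, for the almost Mathieu operator both functions are $\frac12$-H\"older if $|\log\lambda|>2\beta(\omega)$, and neither is H\"older if $|\log\lambda|<2\beta(\omega)$. The proof combines the zero counting of Goldstein--Schlag \cite{GS2} and Han--Schlag \cite{HS1} with a maximum principle on concentric circles.
\end{abstract}

\maketitle

\section{Introduction}

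The subject of this paper is the Jacobi operator
\[
(H_z\phi)(n)=-b(z+(n+1)\omega)\phi(n+1)-b(z+n\omega)\phi(n-1)+a(z+n\omega)\phi(n),\qquad n\in\ZZ .
\]
Here $\omega$ is irrational, and $a,b$ are real valued analytic functions on $\TT=\mathbb R/\ZZ$. The function $b$ may have zeros, but $b\not\equiv0$. The phase $z=x+iy$ ranges over a strip in $\mathbb C/\ZZ$ on which $a,b$ are holomorphic. Put
\[
B(z,E)=\begin{pmatrix}a(z)-E&-b(z)\\ b(z+\omega)&0\end{pmatrix},\qquad
T_{[m,n]}(z,E)=B(z+n\omega,E)\cdots B(z+m\omega,E),
\]
and $T_N=T_{[0,N-1]}$. Define
\[
J(E,y)=\lim_{N\to\infty}\frac1N\int_\TT\log\|T_N(x+iy,E)\|\,dx,\qquad D(y)=\int_\TT\log|b(x+iy)|\,dx,
\]
and write $J(E)=J(E,0)$, $D=D(0)$. The Lyapunov exponent of the unimodular cocycle $B/|\det B|^{1/2}$ is
\[
L(E)=J(E)-D .
\]
It is tied to the integrated density of states $\cN$ by the Thouless formula
\begin{equation}\label{thouless}
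J(E)=\int\log|E-E'|\,d\cN(E'),\qquad E\in\mathbb C .
\end{equation}
For real $E$, Avila's acceleration of $B$ is the nonnegative integer
\[
\kappa(E)=\lim_{y\downarrow0}\frac{J(E,y)-J(E,0)}{2\pi y}.
\]
If $L(E_0)>0$ and $\kappa(E_0)=0$, then $L$ is real analytic near $E_0$. So only $\kappa\ge1$ is of interest. Let $p_n/q_n$ be the convergents of $\omega$, and put
\[
\beta(\omega)=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}=\limsup_{j\to\infty}\frac{-\log\|j\omega\|}{j}.
\]
Every Diophantine frequency has $\beta(\omega)=0$.

\begin{remark}
The following is known when $L(E_0)>0$.
\begin{enumerate}
\item For strongly Diophantine $\omega$, H\"older continuity was proved by Goldstein and Schlag \cite{GS1} for $b\equiv1$. Tao \cite{T} proved it for Jacobi operators, with an unspecified exponent.
\item For $b\equiv1$ and $a$ a trigonometric polynomial of degree $k$, every exponent below $1/(2k)$ was obtained in \cite{GS2}. See \cite{TV} for Jacobi operators. You \cite{Y} conjectured the exponent $1/(2\kappa)$. Han and Schlag \cite{HS1,HS2} obtained every exponent below $1/(2\kappa)$ for Diophantine $\omega$. The endpoint is known for $\kappa=1$, by Avila and Jitomirskaya \cite{AJ} for the almost Mathieu operator and by Ge and Jitomirskaya \cite{GJ} for type I Schr\"odinger operators with $\beta(\omega)=0$.
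\item For $\beta(\omega)>0$ and $b\equiv1$, Han and Schlag \cite{HS3}, improving on \cite{YZ,HZ}, proved H\"older continuity with a small exponent when $L>4\kappa\beta$. For the almost Mathieu operator, the exponent $\frac12$ holds if $|\log\lambda|>C\beta$ with $C$ large \cite{LY}, and H\"older continuity fails if $|\log\lambda|<\frac23\beta$ \cite{ALSZ}.
\end{enumerate}
\end{remark}

Our main result is the following.

\begin{theorem}\label{main}
Let $E_0\in\mathbb R$ and $\kappa=\kappa(E_0)\ge1$. Suppose that
\[
L(E_0)>2\kappa\,\beta(\omega).
\]
Then there are $\rho_0,C>0$, depending on $a,b,\omega,E_0$, such that
\[
|L(E)-L(E')|+|\cN(E)-\cN(E')|\le C|E-E'|^{\frac1{2\kappa}}
\]
for all $E,E'\in(E_0-\rho_0,E_0+\rho_0)$.
\end{theorem}

The second theorem shows that the hypothesis is sharp.

\begin{theorem}\label{amo}
Let $a(x)=2\lambda\cos2\pi x$ with $\lambda>0$, and let $b\equiv1$. If $|\log\lambda|>2\beta(\omega)$, then $L$ and $\cN$ are $\frac12$-H\"older. If $|\log\lambda|<2\beta(\omega)$, then neither is H\"older with any positive exponent.
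\end{theorem}

\begin{remark}
\begin{enumerate}
\item For every $\kappa$, the exponent $1/(2\kappa)$ is optimal, by the examples of Ye and You \cite{YY}.
\item For every $\kappa$, the constant $2\kappa$ is optimal. Take $a=2\lambda\cos2\pi kx$ with $\lambda>1$, and $b\equiv1$. This is the almost Mathieu operator with frequency $k\omega$, and on its spectrum $L=\log\lambda$ and $\kappa=k$. Choose $\omega$ so that $\beta(\omega)>0$ is attained along denominators divisible by $k$. Then $\beta(k\omega)\ge k\beta(\omega)$, so H\"older continuity fails for $0<L<2k\beta(\omega)$. We do not decide the case $L=2\kappa\beta$.
\item Counting the zeros of determinants by the acceleration is an idea of \cite{HS1}. Deducing a local count from a global one by shifting a disc along the orbit goes back to \cite{GS2}. The threshold $2\kappa\beta$ comes from Lemma \ref{long}, and the endpoint exponent from Proposition \ref{noloss}. The negative part of Theorem \ref{amo} exploits band edges of periodic approximants, as \cite{ALSZ} does, but by a different argument.
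\end{enumerate}
\end{remark}

\section{Zeros of the determinants}

We begin with the known facts that we use.

\begin{lemma}\label{global}
The function $J(E,y)$ is continuous in $(E,y)$ and convex in $y$. It is even in $y$ for real $E$. On a horizontal strip free of zeros of $b$, the following hold for $E\in\mathbb C$.
\begin{enumerate}
\item $J(E,\cdot)$ is piecewise affine with slopes in $2\pi\ZZ$.
\item Three conditions are equivalent: the cocycle $B/\sqrt{\det B}$ is uniformly hyperbolic on the line $\im z=y$; $J(E,y)>D(y)$ and $J(E,\cdot)$ is affine near $y$; $H_{x+iy}-E$ is invertible on $\ell^1(\ZZ)$ for every $x$.
\item These conditions are open. Where they hold, the stable and unstable directions are holomorphic in $(z,E)$, and $J(\cdot,y)$ is harmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
For continuity see \cite{AJS}. On a zero free strip, $\det B=b(z)b(z+\omega)$ has even winding number, hence a holomorphic square root. Also $D(y)$ is affine there, with slope in $2\pi\ZZ$. So $B/\sqrt{\det B}$ is an analytic $SL(2,\mathbb C)$ cocycle with exponent $J(E,y)-D(y)$. Statements (1), (3) and the first equivalence in (2) are then in \cite{A}.

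Uniform hyperbolicity gives an exponentially decaying Green function, and so invertibility. Conversely, the matrix $H_z$ is symmetric, so invertibility on $\ell^1$ excludes nonzero bounded solutions. This implies uniform hyperbolicity; see \cite{DFLY}.
\end{proof}

In Sections 2--5 we assume the hypotheses of Theorem \ref{main}. We write $L=L(E_0)$, $J=J(E_0)=L+D$ and $d=2\kappa$, and we fix
\[
\sigma=\frac{L-d\beta(\omega)}2,\quad \theta=\frac1{8(d+1)},\quad \gamma=2\theta,\quad c=\frac{\theta L}{4d},\quad \mu=\min\Big(\frac{\theta L}4,\frac\sigma2\Big).
\]
Constants $C$ depend only on $a,b,\omega,E_0$. The number $\delta\in(0,\frac12)$ is fixed so small that each of the finitely many quantities $C\delta$ below is less than $\min(\sigma,c,\mu)/100$. Constants $C_\delta$ may also depend on $\delta$.

We write $q=q_n$ and assume $n\ge n_0$, with $n_0$ large depending on $\delta$. Thus factors $C_\delta$, powers of $q$, and factors $e^{o(q)}$ can be absorbed in $e^{\delta q}$. The arithmetic hypothesis enters only through
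\begin{equation}\label{arith}
d\,t_n\le(L-\sigma)q_n,\qquad\text{where } t_n:=\log q_{n+1}+10\sqrt{q_n}.
\end{equation}
Distances are taken in $\mathbb C/\ZZ$, the closed disc is $\cD(z,r)$, and zeros are counted with multiplicity.

For an interval $\Lambda\subset\ZZ$, let $f_\Lambda(z)$ be the determinant of the restriction of $H_z-E$ to $\Lambda$. Put $f_\emptyset=1$, $f_N=f_{[0,N-1]}$ and $b_j=b(z+j\omega)$. For $j<k$, induction gives
\begin{equation}\label{entries}
T_{[j,k]}=\begin{pmatrix}f_{[j,k]}&-b_jf_{[j+1,k]}\\ b_{k+1}f_{[j,k-1]}&-b_jb_{k+1}f_{[j+1,k-1]}\end{pmatrix}.
\end{equation}

\begin{lemma}\label{zeros}
There are $y_0\in(0,\frac1{50})$, $\rho_0>0$ and $N_0$ such that $w(s):=\log(1+7y_0/s)$ satisfies $\int_0^1w\le\delta$, and the following hold for real $E$ with $|E-E_0|\le\rho_0$.
\begin{enumerate}
\item For $|\im z|\le y_0$ and $N\ge0$,
\[
\|T_N(z)\|\le C_\delta e^{(J+\delta)N},\qquad |b_1\cdots b_N|\le C_\delta e^{(D+\delta)N}.
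\]
\item For $N\ge N_0$, $f_N$ has at most $(d+\delta)N$ zeros $\zeta$ in $|\im z|\le y_0$, and in this strip
\[
\log|f_N(z)|\ge(J-\delta)N-\sum_\zeta w(|z-\zeta|).
\]
\item There is a set $Y_E\ni0$ of at most $d+1$ points such that $H_{x+iy}-E$ is invertible on $\ell^1$ for all $x$ and all $y\in[-y_0,y_0]\setminus Y_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the uniform upper bound for subadditive cocycles over a uniquely ergodic map \cite{F}, with the logarithms truncated from below if necessary, there is $\ell$ with $\sup_x\|T_\ell(x,E_0)\|<e^{(J+\delta)\ell}$. This persists for $z$ near $\TT$ and $E$ near $E_0$, and we iterate it. The product of the $b_j$ is treated in the same way.

(2) Using Lemma \ref{global}, shrink $y_0$ and $\rho_0$ so that $\int_0^1w\le\delta$ and, for $0<|y|\le2y_0$,
\[
b(x+iy)\ne0,\qquad J(E,y)>D(y),\qquad J(E_0,y)=J+\pi d|y|.
\]
At $E_0$ the cocycle is then uniformly hyperbolic for $0<y<2y_0$. The matrix $B$ preserves neither coordinate axis. So the points where $e_1$ is stable or $e_2$ is unstable are isolated. Decrease $y_0$ slightly so that the line $\im z=y_0$ avoids them. This persists for $E$ near $E_0$.

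Near that line let $u(z)$ be the unstable vector with first coordinate $1$. Write $B(z)u(z)=\xi(z)u(z+\omega)$, and write $e_1$ as $v(z)u(z)$ plus a stable vector. The functions $\xi$ and $v$ do not vanish, and uniformly on the line
\[
f_N(z)=(1+o(1))\,v(z)\prod_{j=0}^{N-1}\xi(z+j\omega).
\]
We have $\int\log|\xi(x+iy)|\,dx=J(E,y)$. So $\xi$ has winding number $-\kappa$ at $E_0$, and hence also for $E$ near $E_0$. Since $f_N(\bar z)=\overline{f_N(z)}$, the argument principle shows that $f_N$ has $dN+O(1)$ zeros in the strip. By unique ergodicity, and after shrinking $\rho_0$, we have $|f_N|\ge e^{(J-\delta)N}$ on both boundary lines for large $N$.

Put $\zeta^*=\bar\zeta+2iy_0$. From $|\sin\pi(x+iy)|^2=\sin^2\pi x+\sinh^2\pi y$ and $\sinh4\pi y_0\le14y_0$ we get, in the strip,
\[
1\le\Big|\frac{\sin\pi(z-\zeta^*)}{\sin\pi(z-\zeta)}\Big|\le1+\frac{7y_0}{|z-\zeta|}.
\]
Multiply $f_N$ by these quotients, one for each zero. The product has no zeros, and the minimum principle gives the lower bound.

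(3) The slopes of $J(E,\cdot)$ at $\pm y_0$ are $\pm\pi d$. At each corner $y\ne0$ the slope increases by at least $2\pi$. Let $Y_E$ consist of these corners and $0$, and apply Lemma \ref{global}(2).
\end{proof}

From now on $E$ is real and $|E-E_0|\le\rho_0$. All estimates are uniform in $E$ and in the center $z_0$.

\begin{lemma}\label{orbit}
Let $|\im z_0|\le y_0/2$.
\begin{enumerate}
\item There is an interval $\Lambda\ni0$ of length $q$, with both endpoints at distance at least $\theta q$ from $0$, such that $f_\Lambda$ has at most $d$ zeros $\zeta_i$ in $\cD(z_0,\frac1{4q})$, and
\[
|f_\Lambda(z)|\ge e^{(J-C\delta)q}\prod_i|z-\zeta_i|\qquad\text{on }\cD(z_0,\tfrac1{8q}).
\]
\item For $k\ge1$ and $\log8q\le t\le Lq$, with $C$ independent of $k$,
\[
\max_{\cD(z_0,e^{-t})}\log\|T_{kq}\|\ge kqJ-(k+1)(dt+C\delta q).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N\ge q$. The points $z_j=z_0-j\omega$, $0\le j<q$, are more than $1/(2q)$ apart. So the discs $\cD(z_j,\frac1{4q})$ are disjoint. Let $k_j$ be the number of zeros of $f_N$ in the $j$-th disc. Let $S_j$ be the sum of $w(|z_j-\zeta|/2)$ over the zeros in the strip that lie outside that disc. A fixed zero contributes to $\sum_jS_j$ at most
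\[
2\sum_{i=1}^{q+1}w\Big(\frac i{8q}\Big)\le16q\int_0^1w\le16\delta q .
\]
Therefore
\begin{equation}\label{sums}
\sum_jk_j\le(d+\delta)N,\qquad\sum_jS_j\le C\delta qN .
\end{equation}
Put $\Lambda_j=[-j,N-1-j]$, so that $f_{\Lambda_j}(z)=f_N(z-j\omega)$. We have $w(s)\le-\log s$ for $s\le\frac12$. Lemma \ref{zeros}(2) thus gives, on $\cD(z_0,\frac1{8q})$,
\begin{equation}\label{local}
\log|f_{\Lambda_j}(z)|\ge(J-\delta)N-S_j+\sum_{i=1}^{k_j}\log|z-\zeta_i|,
\end{equation}
where the $\zeta_i$ are the zeros of $f_{\Lambda_j}$ in $\cD(z_0,\frac1{4q})$.

(1) Take $N=q$. By \eqref{sums}, at most $(1-4\theta)q$ indices have $k_j\ge d+1$, and at most $\theta q$ have $S_j>C\delta q/\theta$. At most $2\theta q+2$ have $\min(j,q-1-j)<\theta q$. Some index is in none of these classes, and we use \eqref{local} for it.

(2) Take $N=(k+1)q$. The mean of $\log|z-\zeta|$ over $|z-z_0|=e^{-t}$ is at least $-t$. Average \eqref{local} over this circle and over $j$. By \eqref{sums} there are $j$ and $z$ with
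\[
\log\|T_{\Lambda_j}(z)\|\ge\log|f_{\Lambda_j}(z)|\ge(k+1)(qJ-dt-C\delta q).
\]
The interval $\Lambda_j$ consists of $[0,kq-1]$ and two pieces of total length $q$. Remove these pieces by Lemma \ref{zeros}(1).
\end{proof}

\section{Green functions at one scale}

Let $\Lambda=[\alpha,\alpha']\ni0$. Let $\psi_\Lambda(z)=((H_z-E)|_\Lambda)^{-1}\delta_0$, extended by zero to $\ZZ$, and put
\[
\eps_\Lambda(z)=(H_z-E)\psi_\Lambda(z)-\delta_0 .
\]
This error is supported at $\alpha-1$ and $\alpha'+1$, and $\|\eps_\Lambda\|_1\le C(|\psi_\Lambda(\alpha)|+|\psi_\Lambda(\alpha')|)$. For $k\in\Lambda$ put $k_-=\min(k,0)$ and $k_+=\max(k,0)$. Cramer's rule gives
\begin{equation}\label{cramer}
\psi_\Lambda(k)=f_{[\alpha,k_--1]}\;b_{k_-+1}\cdots b_{k_+}\;f_{[k_++1,\alpha']}\big/f_\Lambda .
\end{equation}
In this section $|\im z_0|\le y_0/2$.

\begin{lemma}\label{short}
Let $\Lambda$ be as in Lemma \ref{orbit}(1), and let $P=\{\zeta_i\}$. Suppose that $|z-z_0|\le\frac1{8q}$ and $\dist(z,P)\ge e^{-t}$, where $t\ge0$. Then $\|\psi_\Lambda(z)\|_1\le e^{dt+C\delta q}$. If $t\le2cq$, then also $\|\eps_\Lambda(z)\|_1\le e^{-\mu q}$.
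\end{lemma}

\begin{proof}
By \eqref{cramer} and Lemma \ref{zeros}(1), $|\psi_\Lambda(k)|\le e^{dt-L|k|+C\delta q}$. At the endpoints $|k|\ge\theta q$, while $2cd=\theta L/2$.
\end{proof}

It remains to treat $cq\le t\le t_n$. For such $t$ we write
\[
\|X\|_*=\max_{\cD(z_0,e^{-t})}\|X\|.
\]
The point is that the shift by $q\omega$ hardly changes these norms.

\begin{lemma}\label{poly}
Let $cq\le t\le t_n$.
\begin{enumerate}
\item Let $F\not\equiv0$ be holomorphic with $|F|\le e^{C_\delta q}\|F\|_*$ on $\cD(z_0,y_0/2)$. Then the set $P$ of its zeros in $\cD(z_0,e^{-t/2})$ has at most $C_\delta$ points. Moreover $|F(z)|\ge e^{-o(q)}\|F\|_*$ whenever
\begin{equation}\label{adm}
|z-z_0|\le e^{-(1-\gamma)t},\qquad\dist(z,P)\ge e^{-q^{2/3}}\max(e^{-t},|z-z_0|).
\end{equation}
\item Let $|I|\le C_\delta q$ and $\|T_I\|_*\ge e^{J|I|-C_\delta q}$. Then $\log\|T_{I+jq}\|_*=\log\|T_I\|_*+o(q)$ for $|j|\le C_\delta$. Given two such intervals, there is a point $z\in\cD(z_0,e^{-t})$ at which both satisfy $\|T_I(z)\|\ge e^{-o(q)}\|T_I\|_*$.
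\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $F$ has $k$ zeros in $\cD(z_0,R)$, where $e^{-t}\le R\le y_0/4$. Dividing them out and using the maximum principle, we get
\begin{equation}\label{jensen}
\|F\|_*\le(8R/y_0)^k\max_{\cD(z_0,y_0/2)}|F| .
\end{equation}
With $R=e^{-t/2}$ this gives $\#P\le C_\delta$.

Write $F=g\prod_{\zeta\in P}(z-\zeta)$. Then $g$ has no zeros in $\cD(z_0,e^{-t/2})$, and $|g|\le e^{C_\delta q}\|g\|_*$ there. By Harnack's inequality, the oscillation of $\log|g|$ on $\cD(z_0,e^{-3t/4})$ is at most $C_\delta qe^{-t/4}\le1$. Under \eqref{adm} we therefore have
\[
\frac{|F(z)|}{\|F\|_*}\ge\frac1e\prod_{\zeta\in P}\frac{|z-\zeta|}{e^{-t}+|z_0-\zeta|}\ge\frac1e\big(3e^{q^{2/3}}\big)^{-C_\delta}.
\]

(2) Apply (1) to the entry of $T_I$ with the largest norm $\|\cdot\|_*$. We have $\|q\omega\|\le1/q_{n+1}\le e^{10\sqrt q}e^{-t}$. The disc $\cD(z_0+jq\omega,e^{-t})$ contains a point at distance at least $e^{-t}/C_\delta$ from $P$, and this point satisfies \eqref{adm}. Hence $\|T_{I+jq}\|_*\ge e^{-o(q)}\|T_I\|_*$. Exchanging $I$ and $I+jq$ gives the reverse inequality. For the last claim, take a point of $\cD(z_0,e^{-t})$ at distance at least $e^{-t}/C_\delta$ from both zero sets.
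\end{proof}

The next inequality is an elementary relative of the avalanche principle of \cite{GS1}. It requires no hyperbolicity.

\begin{lemma}\label{three}
For $2\times2$ matrices,
\[
\|X_3X_2X_1\|\,\|X_2\|\le\|X_3X_2\|\,\|X_2X_1\|+\|X_3\|\,\|X_1\|\,|\det X_2| .
\]
\end{lemma}

\begin{proof}
For rows $u,u'$ and columns $v,v'$,
\[
(uX_2v)(u'X_2v')-(uX_2v')(u'X_2v)=\det\binom u{u'}\det X_2\,\det(v,v').
\]
Take $u=u_0X_3$ and $v=X_1v_0$, where the unit vectors $u_0,v_0$ realize $\|X_3X_2X_1\|$. Take unit vectors $u',v'$ that realize $\|X_2\|$.
\end{proof}

\begin{lemma}\label{long}
Let $cq\le t\le t_n$. There are an interval $\Lambda\subset[-q,q]$, with $0\in\Lambda$ and $|\Lambda|\ge q$, and a set $P$ of at most $C_\delta$ points, with the following properties. The set $P$ contains the zeros of $f_\Lambda$ in $\cD(z_0,e^{-t/2})$. Its other points are zeros in that disc of some $b_j$, $|j|\le q$. If $z$ satisfies \eqref{adm} and $|z-z_0|\le e^{-t}$, then
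\begin{equation}\label{longest}
\|\psi_\Lambda(z)\|_1\le e^{dt+C\delta q},\qquad\|\eps_\Lambda(z)\|_1\le e^{-\mu q}.
\end{equation}
In addition, at least one of the following holds.
\begin{enumerate}
\item[(a)] For the same $z$, $\|\psi_\Lambda(z)\|_1\le e^{dt}$.
\item[(b)] $f_\Lambda$ has at most $d$ zeros in $\cD(z_0,e^{-(1-\gamma)t})$, and $\|\eps_\Lambda(z)\|_1\le e^{-\mu q}$ for all $z$ satisfying \eqref{adm}.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=\lfloor\sigma q/(8L)\rfloor\le q/16$ and $K=\lceil1/\delta\rceil+1$.

\emph{Step 1: growth over one period.} For $1\le k\le K$ let $\ell_k=\log\|T_{[m,m+kq-1]}\|_*$. Lemma \ref{orbit}(2), with center $z_0+m\omega$, gives
\begin{equation}\label{ellk}
\ell_k\ge kqJ-(k+1)(dt+C\delta q).
\end{equation}
So Lemma \ref{poly}(2) applies to these intervals. Note that $|\det T_I|\le C_\delta e^{2(D+\delta)|I|}$. Apply Lemma \ref{three} to consecutive blocks of lengths $(k-1)q$, $q$, $q$, at a point where both factors on the left are nearly maximal. For $2\le k<K$ this gives
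\[
\ell_{k+1}+\ell_1\le\max\big(\ell_k+\ell_2,\ \ell_{k-1}+\ell_1+2(D+\delta)q\big)+o(q).
\]
Let $\Theta=\max(\ell_2-\ell_1,(D+\delta)q)$. By induction, $\ell_k\le\ell_1+(k-1)\Theta+o(q)$. Take $k=K$, and use \eqref{ellk}, the bound $\ell_1\le(J+2\delta)q$, and $K-1\ge1/\delta$. Together with \eqref{arith} we obtain
\begin{equation}\label{Theta}
\Theta\ge qJ-dt-C\delta q\ge(D+\sigma-C\delta)q .
\end{equation}
In particular $\Theta=\ell_2-\ell_1$. Since $\ell_2\le2\ell_1+o(q)$, we also have $\ell_1\ge\Theta-o(q)$.

\emph{Step 2: the choice of $\Lambda$.} Let
\[
X_1=T_{[m-q,m-1]},\qquad X_2=T_{[m,q-m-1]},\qquad X_3=T_{[q-m,q+m-1]},
\]
and $\ell=\log\|X_2\|_*$. Then $\log\|X_3\|_*\le2mJ+C\delta q$. Since $\log\|X_3X_2\|_*=\ell_1$, it follows that
\begin{equation}\label{ell}
\ell\ge\Theta-2mJ-C\delta q .
\end{equation}
Thus Lemma \ref{poly}(2) applies to $X_2$ as well, and Lemma \ref{three} gives
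\[
\Theta+\ell\le\max\big(\log\|X_2X_1\|_*,\ 2mJ+2(q-2m)D\big)+C\delta q .
\]
If the second term were the maximum, \eqref{ell} would give $2\Theta\le2qD+4mL+C\delta q$. As $4mL\le\sigma q/2$, this contradicts \eqref{Theta}. So the first term is the maximum.

Define $\Delta$ by $\ell=(q-2m)J-\Delta$. Let $F$ be the entry of $X_2X_1=T_{[m-q,q-m-1]}$ with the largest norm $\|\cdot\|_*$. We have shown that
\begin{equation}\label{Flow}
\log\|F\|_*\ge2(q-m)J-dt-\Delta-C\delta q .
\end{equation}
By \eqref{entries}, $F=\pm\beta_1\beta_2f_\Lambda$, where $\beta_1\in\{1,b_{m-q}\}$ and $\beta_2\in\{1,b_{q-m}\}$. Here $\Lambda$ is $[m-q,q-m-1]$ with the corresponding endpoints removed. By \eqref{Theta} and \eqref{ell}, $\Delta\le Cq$. So Lemma \ref{poly}(1) applies to $F$, and it provides $P$.

\emph{Step 3: the numerators.} Multiply the numerator and denominator of \eqref{cramer} by $\beta_1\beta_2$. By \eqref{entries},
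\[
|\psi_\Lambda(k)|\le C_\delta e^{(D+\delta)|k|}\,\|T_{[m-q,k_--1]}\|\,\|T_{[k_++1,q-m-1]}\|\big/|F| .
\]
By Lemma \ref{zeros}(1) and \eqref{Flow}, every $z$ satisfying \eqref{adm} has
\begin{equation}\label{crude}
|\psi_\Lambda(k)|\le e^{dt+\Delta-L|k|+C\delta q}.
\end{equation}
If $k\ge-m$, the left interval contains $[m-q,-m-1]$. If $k<m$, the right interval contains $[m,q-m-1]$. On $\cD(z_0,e^{-t})$ each such inclusion improves the bound by a factor $e^{-\Delta+C\delta q}$, by the definition of $\Delta$ and Lemma \ref{poly}(2). So if also $|z-z_0|\le e^{-t}$, then
\begin{equation}\label{fine}
|\psi_\Lambda(k)|\le e^{dt-L|k|+C\delta q}\ \text{ for all }k,\qquad|\psi_\Lambda(k)|\le e^{dt-\Delta+C\delta q}\ \text{ for }|k|<m .
\end{equation}
At the endpoints of $\Lambda$, \eqref{arith} gives $dt-L|k|\le-\frac78\sigma q+C$. This proves \eqref{longest}.

\emph{Step 4: the alternative.} Let $\nu=\min(\sigma,c)/8$. If $\Delta\ge\nu q$, then \eqref{fine} and $Lm\ge\nu q-L$ give (a).

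Suppose $\Delta<\nu q$. Then \eqref{crude} gives the error bound in (b). Also $\Delta<t/8$, so by \eqref{Flow} and Lemma \ref{zeros}(1),
\[
\|F\|_*\ge e^{-(d+1/4)t}\max_{\cD(z_0,y_0/2)}|F| .
\]
We have $(d+1)(1-\gamma)=d+\frac34$. Hence \eqref{jensen} shows that $F$, and therefore $f_\Lambda$, has at most $d$ zeros in $\cD(z_0,e^{-(1-\gamma)t})$.
\end{proof}

Let $Z_n$ be the set of zeros in $|\im z|\le y_0$ of all $f_\Lambda$ with $\Lambda\subset[-q,q]$ and $|\Lambda|\ge q$, and of all $b_j$ with $|j|\le q$. By Lemma \ref{zeros}(2), $\#Z_n\le q^4$.

\begin{corollary}\label{glue}
Let $|\im z|\le y_0/2$ and $0\le t\le t_n$. Let $\phi$ have finite support, and suppose that $\dist(z+k\omega,Z_n)\ge e^{-t}$ for every $k$ in that support. Then
\[
\|\phi\|_1\le e^{dt+C\delta q}\|(H_z-E)\phi\|_1 .
\]
\end{corollary}

\begin{proof}
For each such $k$, apply Lemma \ref{short} if $t\le cq$ and Lemma \ref{long} otherwise, at the center $z+k\omega$. Translate the result by $k$. We get $\psi^k$ and $\eps^k$, supported within distance $q+1$ of $k$, with
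\[
(H_z-E)\psi^k=\delta_k+\eps^k,\qquad\|\psi^k\|_1\le e^{dt+C\delta q},\qquad\|\eps^k\|_1\le e^{-\mu q}.
\]
Since $H_z$ is a symmetric matrix,
\[
\phi(k)=\sum_j\psi^k(j)\,((H_z-E)\phi)(j)-\sum_j\eps^k(j)\phi(j).
\]
Sum the absolute values over $k$. Each $j$ occurs at most $2q+3$ times, and $(2q+3)e^{-\mu q}\le\frac12$.
\end{proof}

\section{Using the maximum principle}

The bounds of Section 3 carry a loss $e^{C\delta q}$, which we now remove. Put
\[
\tau_n=\log8q_n+\sum_{k<n}\sqrt{q_k},
\]
and say that $t$ has \emph{level} $n$ if $\tau_n<t\le\tau_{n+1}$. Since $q_{k+2}\ge2q_k$, for large $n$ we have
\begin{equation}\label{tau}
\tau_n<cq_n/2,\qquad\tau_{n+1}\le t_n-2\sqrt{q_n}.
\end{equation}

\begin{prop}\label{noloss}
There is a constant $A$ with the following property. Let $|\im z_0|\le y_0/4$, let $t$ have level $n\ge n_0$, and let $q=q_n$. Then there are an interval $\Lambda(t)\subset[-q,q]$ and a set $P(t)$ of at most $C_\delta$ points such that
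\begin{equation}\label{nl}
\|\eps_{\Lambda(t)}(z)\|_1\le e^{-\mu q},\qquad\|\psi_{\Lambda(t)}(z)\|_1\le A\min\big(|z-z_0|,\dist(z,P(t))\big)^{-d}
\end{equation}
whenever $e^{-t-\sqrt q}\le|z-z_0|\le e^{-t}$ and $\dist(z,P(t))\ge|z-z_0|/q$.
\end{prop}

\begin{proof}
Take $\Lambda(t)$ and $P(t)$ from Lemma \ref{short} if $t\le cq$, and from Lemma \ref{long} if $t>cq$. These lemmas give the first bound in \eqref{nl}. Let $A(t)\ge1$ be the least constant for which the second bound holds.

Two cases are immediate. If $n=n_0$ and $t\le cq$, then $A(t)\le e^{C\delta q_{n_0}}$. If $t>cq$ and (a) holds, then $A(t)=1$. In all other cases put
\[
(t',n')=\begin{cases}(\tau_n-\sqrt{q_{n-1}},\ n-1),&t\le cq,\\ ((1-\gamma)t,\ n),&t>cq,\end{cases}\qquad q'=q_{n'}.
\]
Then $t'$ has level $n'$, and $\log8q\le t'\le t-\sqrt{q'}$. Moreover $f_{\Lambda(t)}$ has at most $d$ zeros in $\cD(z_0,e^{-t'})$, all of them in $P(t)$. We claim that
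\begin{equation}\label{rec}
A(t)\le(1+C/q')\,A(t').
\end{equation}

First choose $R\in[e^{-t'-\sqrt{q'}},e^{-t'}]$ so that the circle $\Gamma=\{|z-z_0|=R\}$ satisfies two conditions:
\begin{enumerate}
\item[(i)] no $\zeta\in P(t)\cup P(t')$ has $R/q'\le|\zeta-z_0|\le Rq'$;
\item[(ii)] $\dist(\Gamma,\zeta-k\omega)\ge R/q'^5$ for all $\zeta\in Z_{n'}$ and $|k|\le q$.
\end{enumerate}
Condition (i) removes at most $C_\delta$ intervals of length $2\log q'$ from a range of $\log R$ of length $\sqrt{q'}$. So it holds on some interval $[R_1,2R_1]$. Since $R\le\frac1{8q}$, only points in $\cD(z_0,\frac1{4q})$ matter in (ii). Each $\zeta$ gives at most three such points. Hence (ii) removes from $[R_1,2R_1]$ a set of measure at most $12R_1/q'$, and $R$ exists.

Let $z\in\Gamma$. By (i), its distance from $P(t)\cup P(t')$ is at least $(1-1/q')R$, and $R\ge e^{-t}$. So $\|\eps_{\Lambda(t)}(z)\|_1\le e^{-\mu q}$, by Lemma \ref{short} or by (b). Also \eqref{nl} holds at $z$ for $t'$, with the constant $A(t')$. The difference $\phi=\psi_{\Lambda(t)}(z)-\psi_{\Lambda(t')}(z)$ is supported in $[-q,q]$, and $\|(H_z-E)\phi\|_1\le2e^{-\mu q'}$.

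By (ii) and \eqref{tau}, Corollary \ref{glue} applies at the index $n'$, with $\log(q'^5/R)$ in place of $t$. It gives $\|\phi\|_1\le R^{-d}e^{-\mu q'/2}$. Therefore
\[
\|\psi_{\Lambda(t)}\|_1\le(1+C/q')A(t')R^{-d}\qquad\text{on }\Gamma .
\]
Let $\zeta_1,\dots,\zeta_k$, $k\le d$, be the zeros of $f_{\Lambda(t)}$ inside $\Gamma$. By (i) they lie within $R/q'$ of $z_0$. The function $\psi_{\Lambda(t)}(z)\prod_i(z-\zeta_i)$ is holomorphic on $\cD(z_0,R)$. By the maximum principle, in this disc
\[
\|\psi_{\Lambda(t)}(z)\|_1\le(1+C/q')A(t')R^{-d}\prod_{i=1}^k\frac{(1+1/q')R}{|z-\zeta_i|}.
\]
Since $k\le d$ and $|z-z_0|\le R$, this proves \eqref{rec}.

Now iterate $t\mapsto t'$. Each level is visited at most $C$ times, because $t\le Lq$ and the second rule is used only while $t>cq$. The iteration ends in one of the two immediate cases. Hence
\[
A(t)\le e^{C\delta q_{n_0}}\prod_{n\ge n_0}(1+C/q_n)^C<\infty .\qedhere
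\]
\end{proof}

\begin{theorem}\label{resolvent}
There are $r_0,A_1>0$ such that for $0<r\le r_0$, $|y|\le y_0/8$ and $\dist(y,Y_E)\ge r$,
\[
\sup_x\|(H_{x+iy}-E)^{-1}\|_{\ell^1\to\ell^1}\le A_1r^{-d}.
\]
\end{theorem}

\begin{proof}
Let $t=\log(2/r)$. For small $r_0$ it has level $n\ge n_0$; put $q=q_n$. By Lemma \ref{zeros}(3), $G(z)=(H_z-E)^{-1}$ is holomorphic on $|\im z-y|<r$.

Choose $y_-<y<y_+$ with $\frac r2\le|y_\pm-y|\le\frac{3r}4$, both at distance at least $r/q^5$ from the imaginary parts of the points of $Z_n$. Corollary \ref{glue} applies on the lines $\im z=y_\pm$ to every finitely supported $\phi$. By density and the maximum principle,
\[
\|G(z)\|\le r^{-d}e^{C\delta q}\qquad\text{for }y_-\le\im z\le y_+ .
\]
Let $z_0=x+iy$. Choose a circle about $z_0$, with radius in $[r/4,r/2]$, at distance at least $r/C_\delta$ from $P(t)$. On it $G\delta_0=\psi_{\Lambda(t)}-G\eps_{\Lambda(t)}$. So Proposition \ref{noloss} gives
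\[
\|G\delta_0\|_1\le C_\delta Ar^{-d}+r^{-d}e^{C\delta q-\mu q}\le A_1r^{-d}.
\]
The same bound holds at the center $z_0$. The $k$-th column of $G(z_0)$ is a translate of $G(z_0+k\omega)\delta_0$. The operator norm on $\ell^1$ is the supremum of the norms of the columns, and the theorem follows.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The number $\delta$ plays no further role, and we now let $C$ depend on it. Fix a real $E$ with $|E-E_0|\le\rho_0$. For small $\eta>0$ put $r=(2A_1\eta)^{1/d}$. Since $\#Y_E\le d+1$, there is $y\in(0,(2d+3)r]$ with $\dist(y,Y_E)\ge r$.

By Theorem \ref{resolvent}, $H_{x+iy}-E'$ is invertible for all $x$ and all complex $E'\in\cD(E,\eta)$. By Lemma \ref{global}, $h_\eta:=J(\cdot,y)$ is harmonic on this disc. The function $J(E',y)$ is locally bounded and convex in $y$, so it is Lipschitz in $y$ near $0$, locally uniformly in $E'$. Thus, for $\eta\le\eta_0$,
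\begin{equation}\label{harm}
|J(E')-h_\eta(E')|\le C\eta^{1/d},\qquad E'\in\cD(E,\eta),
\end{equation}
with $C$ and $\eta_0$ independent of $E$.

Consider the means of $J(\cdot)$ over the circles of radii $\eta$ and $\eta/2$ about $E$. By \eqref{thouless}, their difference is at least $\log2$ times the $d\cN$-measure of $[E-\eta/2,E+\eta/2]$. By \eqref{harm}, it is at most $2C\eta^{1/d}$. This proves the estimate for $\cN$.

Let $\eta_j=2^{-j}\eta_0$. By \eqref{harm} and the gradient estimate for harmonic functions,
\[
|\nabla(h_{\eta_{j+1}}-h_{\eta_j})|\le C\eta_j^{1/d-1}\qquad\text{on }\cD(E,\eta_{j+2}).
\]
Since $d\ge2$, summation gives $|\nabla h_{\eta_j}|\le C\eta_j^{1/d-1}$ on $\cD(E,\eta_{j+1})$. If $\eta_{j+2}<|E-E'|\le\eta_{j+1}$, then this bound and \eqref{harm} yield
\[
|L(E)-L(E')|=|J(E)-J(E')|\le C\eta_j^{1/d}\le C|E-E'|^{\frac1{2\kappa}} .
\]
Larger values of $|E-E'|$ are covered by increasing $C$.
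\end{proof}

\section{Proof of the sharpness theorem}

Let $a=2\lambda\cos2\pi x$ and $b\equiv1$, and denote the spectrum by $\Sigma$. We use four standard facts.
\begin{enumerate}
\item Aubry duality: $\cN_\lambda(E)=\cN_{1/\lambda}(E/\lambda)$, and so $L_\lambda(E)=\log\lambda+L_{1/\lambda}(E/\lambda)$.
\item For $\lambda>1$ and $E\in\Sigma$, one has $L(E)=\log\lambda$ and $\kappa(E)=1$; see \cite{BJ,A}.
\item Chambers' formula: with a hat marking the frequency $p_n/q$, where $q=q_n$,
\[
\tr\hat T_q(z,E)=Q(E)\pm2\lambda^q\cos2\pi qz .
\]
The polynomial $Q$ has degree $q$ and real zeros. The union of the spectra over real phases is $\hat\Sigma=\{|Q|\le2+2\lambda^q\}$.
\item The Hausdorff distance between $\Sigma$ and $\hat\Sigma$ is at most $C|\omega-p_n/q|^{1/2}$. For this and for (3), see \cite{AMS}.
\end{enumerate}

\begin{lemma}\label{edge}
Let $0<\log\lambda<2\beta(\omega)$ and $E_*=\min\Sigma$. There are $c_1>0$ and a sequence of numbers $s\downarrow0$ along which
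\[
\int\frac{d\cN(E')}{E'-E_*+s}\le s^{-\frac12+c_1}.
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$ with $\beta(\omega)>\frac12\log\lambda+4\eta$. Take large $q=q_n$ with $h:=\|q\omega\|\le\lambda^{-q/2}e^{-4\eta q}$, and put
\[
s=\lambda^{-q}e^{-2\eta q},\qquad M=\lfloor e^{2\eta q}\rfloor,\qquad E=E_*-s .
\]
Let $\delta$ be small compared with $\eta$ and $\log\lambda$. As in Section 2, $C$ does not depend on $\delta$. Then
\begin{equation}\label{scales}
e^{C\delta q}\big(\lambda^{-q}M^{-2}+(Mh)^2\big)=o(s).
\end{equation}
We have $H_x-E\ge s$. The integral in the lemma equals $\int_\TT g$, where $g(x)=(H_x-E)^{-1}(0,0)>0$. Since $\lambda^{q/2}=s^{-1/2}e^{-\eta q}$, it suffices to prove
\begin{equation}\label{goal}
\int_\TT g\le e^{C\delta q}\lambda^{q/2}.
\end{equation}

\emph{Step 1: a nonresonant block.} Lemma \ref{zeros}(1) uses no arithmetic hypothesis, so it holds near $E_*$. On $[-q,q]$ the matrices $B$ for the two frequencies differ by $O(h)$. Expanding the products, we get
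\begin{equation}\label{per}
\|T_I\|\le C_\delta(\lambda e^\delta)^{|I|},\qquad\|T_I-\hat T_I\|\le he^{C\delta q}\lambda^{|I|}
\end{equation}
for $I\subset[-q,q]$, $|\im z|\le y_0$ and energies near $E_*$.

At $\hat E=\min\hat\Sigma$ we have $Q=2+2\lambda^q$, and all zeros of $Q$ lie in $(\hat E,\hat E+C]$. Hence $-Q'(\hat E)\ge q\lambda^q/C$. Differentiating the trace twice and using \eqref{per} gives $|Q''|\le\lambda^qe^{C\delta q}$ near $E_*$. Since $|E-\hat E|\le s+C\sqrt h$, it follows that for every $x$
\[
\sum_{-q<m\le0}\hat f_{[m+1,m+q-1]}(x)=-Q'(E)\ge q\lambda^q/C .
\]
Put $F=f_{[1,q-1]}$. By \eqref{per} there is $c_0>0$ such that every $x$ has some $m\in(-q,0]$ with
\begin{equation}\label{cover}
x+m\omega\in X:=\{x'\in\TT:F(x')\ge2c_0\lambda^q\}.
\end{equation}
Let $\varrho=e^{-2\delta q}$. By Cauchy's estimate, $|F|\ge c_0\lambda^q$ on the complex $5\varrho$-neighborhood of $X$. Let $X_k$ be the real $k\varrho$-neighborhood of $X$.

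\emph{Step 2: reduction to $q\ZZ$.} Let $\cK_x$ be the Schur complement of $H_x-E$ on the sites $jq$, $j\in\ZZ$. Its inverse is the compression of $(H_x-E)^{-1}$ to these sites. So $\cK_x\ge s$ and $g(x)=\cK_x^{-1}(0,0)$. The matrix $\cK_x$ is tridiagonal. For real, finitely supported $v$, Cramer's rule gives
\begin{equation}\label{form}
\langle v,\cK_xv\rangle=\sum_j\frac{(v_{j+1}-v_j)^2}{F(x+jq\omega)}+\sum_jW(x+jq\omega)v_j^2,
\end{equation}
where
\[
W(z)=a(z)-E-\frac{f_{[2,q-1]}(z)+1}{F(z)}-\frac{f_{[1-q,-2]}(z)+1}{F(z-q\omega)} .
\]
For the rational frequency the same formula gives $\hat F\hat W=\tr\hat T_q-2$. Hence, on the complex $4\varrho$-neighborhood of $X$, \eqref{per} gives $|W|\le e^{C\delta q}$ and
\begin{equation}\label{V}
V:=\lambda^{-q}FW=\lambda^{-q}(Q(E)-2)\pm2\cos2\pi qz+O(he^{C\delta q}).
\end{equation}
By Cauchy's estimate, on $X_3$ we have $|W''|\le e^{C\delta q}$, and \eqref{V} may be differentiated twice.

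\emph{Step 3: a pointwise bound.} Let $\chi_j=\max(0,1-|j|/M)$. For $x\in X_2$, insert $v=\chi$ in \eqref{form} and expand $W$ about $x$. The linear term cancels because $\chi$ is even. From $\cK_x\ge s$ we get
\[
s\le C\lambda^{-q}M^{-2}+W(x)+e^{C\delta q}(Mh)^2 .
\]
By \eqref{scales}, $W\ge s/2$ on $X_2$. For $x\in X_1$ and $|u|\le Mh$ it follows that
\begin{equation}\label{Wlow}
W(x+u)\ge\tfrac12\big(W(x)+W(x+2u)\big)-e^{C\delta q}u^2\ge\tfrac14W(x).
\end{equation}

Fix $x\in X_1$. Let $\phi=\cK_x^{-1}\delta_0$ and $v=\chi\phi$. Then $v_0=g(x)$ and $s\|\phi\|_2^2\le g(x)$. By \eqref{scales},
\[
\langle v,\cK_xv\rangle=\langle\chi^2\phi,\cK_x\phi\rangle+\sum_j\frac{(\chi_{j+1}-\chi_j)^2\phi_j\phi_{j+1}}{F(x+jq\omega)}\le2g(x).
\]
On the other hand $v_0^2\le\|v\|_2\|\nabla v\|_2$, where $(\nabla v)_j=v_{j+1}-v_j$. So \eqref{form}, \eqref{per} and \eqref{Wlow} give
\[
\langle v,\cK_xv\rangle\ge e^{-C\delta q}\lambda^{-q}\|\nabla v\|_2^2+\tfrac14W(x)\|v\|_2^2\ge e^{-C\delta q}\lambda^{-q/2}W(x)^{1/2}g(x)^2 .
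\]
Since $W\ge e^{-C\delta q}V$, we conclude that
\begin{equation}\label{gpoint}
g\le e^{C\delta q}\lambda^{q/2}V^{-1/2}\qquad\text{on }X_1 .
\end{equation}

\emph{Step 4: integration.} The set $X_1$ has at most $1/\varrho$ components. Cut them at the multiples of $1/(8q)$. By \eqref{V}, on each resulting arc either $|V'|\ge1$ throughout or $|V''|\ge1$ throughout. So on each arc the set $\{V\le u\}$ has measure at most $C\sqrt u$. As $V\ge c_0s/2$, the integral of $V^{-1/2}$ over an arc is at most $C\log(1/s)$. By \eqref{gpoint}, $\int_{X_1}g\le e^{C\delta q}\lambda^{q/2}$.

For general $x$, take $x'=x+m\omega\in X$ as in \eqref{cover}. Then $g(x)=(H_{x'}-E)^{-1}(k,k)$ with $k=-m$. Suppose $k\ne0$, and let $G$ be the inverse of $H_{x'}-E$ restricted to $[1,q-1]$. Its entries are at most $e^{C\delta q}$, by Cramer's rule. Block inversion gives
\[
g(x)=G(k,k)+\langle\xi,\cK_{x'}^{-1}\xi\rangle,\qquad\xi=G(k,1)\delta_0+G(k,q-1)\delta_1 .
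\]
Hence $g(x)\le e^{C\delta q}(1+g(x')+g(x'+q\omega))$, and this also holds for $k=0$. Both $x'$ and $x'+q\omega$ lie in $X_1$. Summing over the $q$ possible values of $m$ and integrating, we obtain \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amo}]
The case $\lambda=1$, $\beta(\omega)>0$ is contained in \cite[Theorem 2]{ALSZ}. By duality we may assume $\lambda>1$. If $\log\lambda>2\beta(\omega)$, then Theorem \ref{main} applies with $\kappa=1$ at every point of the compact set $\Sigma$. Off $\Sigma$ both functions are smooth. This gives the first assertion.

Let $\log\lambda<2\beta(\omega)$. We first recall the Combes--Thomas bound. For any Schr\"odinger operator, conjugation by $e^{pn}$ lowers the real part by at most $2(\cosh p-1)$. So at a small distance $s$ below the spectrum, the Green function decays at a rate at least $\sqrt s/2$, and the Lyapunov exponent is at least $\sqrt s/2$. Applied to the coupling $1/\lambda$, this gives
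\begin{equation}\label{CT}
L(E_*-s)-L(E_*)=L_{1/\lambda}\big((E_*-s)/\lambda\big)\ge\sqrt s/C .
\end{equation}

Let $\nu$ be the image of $d\cN$ under $E'\mapsto u=E'-E_*$. By \eqref{thouless}, the left side of \eqref{CT} equals $\int\log(1+s/u)\,d\nu(u)$, which is at least $\nu([0,s])\log2$. So if either $L$ or $\cN$ were H\"older, we would have $\nu([0,u])\le Cu^\alpha$ for some $\alpha\in(0,1]$.

The range $u\le s^{1/\alpha}$ would then contribute at most $Cs\log(1/s)$ to the integral. For larger $u$ we have
\[
\log\Big(1+\frac su\Big)\le\frac s{s+u}\Big(1+\log\Big(1+\frac su\Big)\Big)\le\frac{Cs\log(1/s)}{s+u}.
\]
Along the sequence of Lemma \ref{edge} we would get
\[
L(E_*-s)-L(E_*)\le C\big(s+s^{\frac12+c_1}\big)\log(1/s),
\]
which contradicts \eqref{CT}.
\end{proof}

\end{document}
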